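\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{lem}[dfn]{Lemma}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\tree}{\mathtt{tree}}
\newcommand{\rank}{\mathtt{rank}}
\newcommand{\wt}{\mathbf{w}}
\newcommand{\host}{\widehat{G}}

\title{Solving Feedback Vertex Set and other deletion problems\\ in subexponential parameterized time and polynomial space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hegerfeld and Kratsch (STACS 2020) showed that Cut\&Count runs in polynomial space on shallow elimination forests. From this they recovered the $\Oh^*(3^k)$-time polynomial-space algorithm for \textsc{Feedback Vertex Set}, where $k$ is the solution size. Much work has gone into lowering this base, and into obtaining some constant base for the more general \textsc{Planar $\mathcal F$-Deletion} problem. The Exponential-Time Hypothesis implied that a base larger than $1$ is necessary. Its recent refutation does not directly improve these algorithms, because the input graph may have far more than $k$ vertices.

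We show that no base larger than $1$ is necessary. Let $\Pi$ be any graph class of bounded treewidth that is definable in counting monadic second-order logic. We decide whether $k$ vertex deletions turn an arbitrary $n$-vertex graph into a member of $\Pi$, deterministically, in time $2^{\Oh(k/(\log k)^{1/23})} n^{\Oh(1)}$ and polynomial space. This covers \textsc{Feedback Vertex Set}, deletion to bounded treedepth or treewidth, and \textsc{Planar $\mathcal F$-Deletion} for every $\mathcal F$. The proof combines a sparsification lemma for deletion problems with short certificates built from elimination forests. It uses the contraction theorem behind the refutation as a black box.
\end{abstract}

\section{Introduction}

Once a problem is known to be fixed-parameter tractable, one asks how slowly the running time can grow with the parameter, and whether the best running time can be reached in polynomial space. Both questions are especially hard for global constraints such as connectivity and acyclicity. The Cut\&Count technique of Cygan et al.~\cite{CNPPRW} handles such constraints in time single-exponential in the treewidth. Hegerfeld and Kratsch~\cite{HK} obtained the same bases in polynomial space when the parameter is the depth $d$ of a given elimination forest.

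The standard test case is \textsc{Feedback Vertex Set}, which asks to delete at most $k$ vertices so that a forest remains. A solution of size $k$ yields an elimination forest of depth $k+\Oh(\log n)$. Hence the algorithm of~\cite{HK} reproves the $\Oh^*(3^k)$-time polynomial-space bound of~\cite{CNPPRW}.\footnote{We write $\Oh^*(f)$ for $f\cdot n^{\Oh(1)}$.} Li and Nederlof~\cite{LN} lowered the base to $2.8446$, and to $2.7$ with exponential space. These algorithms are randomized, and Iwata and Kobayashi~\cite{IK} gave a deterministic one with base $3.460$. A broad generalization is \textsc{Planar $\mathcal F$-Deletion}, where the remaining graph must have no minor from a fixed finite family $\mathcal F$ that contains a planar graph. Fomin et al.~\cite{FLMS} solved it in time $\Oh^*(2^{\Oh(k)})$ when the graphs in $\mathcal F$ are connected, and Kim et al.~\cite{Kim} removed this restriction.

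The Exponential-Time Hypothesis (ETH) implied that these exponents must be linear in $k$. In October 2026, ETH was refuted~\cite{OpenAI,Anthropic}. The new algorithms are subexponential in the number of variables of a formula, so they apply most readily to problems that have kernels with $\Oh(k)$ vertices, such as \textsc{Vertex Cover}. No such kernel is known for \textsc{Feedback Vertex Set}. Nor should one expect all single-exponential algorithms to improve: \textsc{Connected Vertex Cover} has an $\Oh^*(2^{o(k)})$-time algorithm only if $\mathsf{FPT}=\mathsf{W[1]}$~\cite{KK}. The same then holds for time $\Oh^*(2^{o(d)})$, since a maximal matching in a yes-instance gives an elimination forest of depth at most $2k+1$. This raises the question of which global constraints force exponential dependence on the parameter.

\paragraph*{Our contribution.}
We show that acyclicity does not, and that neither does any other definable constraint that bounds the treewidth of the remaining graph. Call a graph class $\Pi$ \emph{admissible} if it has bounded treewidth and is definable in counting monadic second-order logic (CMSO). For every admissible $\Pi$, we find at most $k$ vertices whose deletion leaves a graph in $\Pi$, if there are any, deterministically in time
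\[
 2^{\Oh(k/(\log k)^{1/23})}\cdot n^{\Oh(1)}
\]
and polynomial space (Theorem~\ref{thm:main}). The input graph is arbitrary, and $\Pi$ need not be closed under subgraphs or disjoint unions. In particular:
\begin{itemize}
 \item \textsc{Feedback Vertex Set} can be solved deterministically in time $\Oh^*(2^{o(k)})$ and polynomial space.
 \item So can \textsc{Planar $\mathcal F$-Deletion} for every $\mathcal F$. This includes deletion to treedepth, pathwidth, or treewidth at most $\eta$, for every fixed $\eta$.
 \item A largest induced subgraph that belongs to a fixed admissible class can be found in time $2^{o(n)}$ and polynomial space.
\end{itemize}

The proof has two main steps. The first is a sparsification lemma. Single-exponential algorithms typically take a known solution $S$ and guess its intersection with an optimal one, which already costs $2^{|S|}$. We only ask questions about the optimal solution that are rarely answered with yes, so there are $2^{o(k)}$ possible answer sequences. When no such question is left, the graph consists of almost linearly many pieces with small boundaries.

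The second step checks membership in $\Pi$. Writing down a decomposition of a graph of size $M$ takes about $M\log M$ bits, but the contraction theorem saves only a factor of $\sqrt{\log M}$ in the exponent. We use a balanced elimination forest whose subtrees are connected. Most of its subtrees are small, so their neighbors can be named by short paths. This gives a certificate with $\Oh(M\log\log M)$ bits.

\paragraph*{Related work.}
The first phase of our sparsification adapts the bag-marking algorithm of Kim et al.~\cite{Kim}, who run it after guessing which vertices of $S$ are deleted. Branching on sparse answer sequences goes back to the container method of Kleitman and Winston~\cite{KW} and the sparsification lemma of Impagliazzo, Paturi, and Zane~\cite{IPZ}. Replacing pieces by small equivalent graphs is the protrusion technique of Bodlaender et al.~\cite{Meta}. Decompositions of logarithmic depth have been used to certify logical properties in distributed computing~\cite{FMRT}. For largest induced subgraphs of bounded treewidth with a CMSO property, Fomin, Todinca, and Villanger~\cite{FTV} obtained time $\Oh(1.7347^n)$.

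Since the refutation of ETH, Kundu et al.~\cite{KPSXZ} have developed a framework that transfers the new satisfiability algorithms to parameterized problems. Koana, Kumabe, and Nederlof~\cite{KKN} and Ajaykrishnan et al.~\cite{ELSXa} used container arguments to solve Hamiltonicity in time $2^{o(n)}$. The introduction of~\cite{ELSXa} lists further $2^{o(n)}$-time algorithms, including ones for feedback vertex sets, induced trees, and induced paths. Closest to our work is the $\Oh^*(2^{o(k)})$-time algorithm for undirected $k$-\textsc{Path} by Ajaykrishnan et al.~\cite{ELSXb}. We take from it the idea of encoding only the nonzero wires of a network; Lemma~\ref{lem:light} is a variable-length version of that idea. We are not aware of an earlier $\Oh^*(2^{o(k)})$ bound for \textsc{Planar $\mathcal F$-Deletion} on general graphs.

\paragraph*{Organization.}
Section~\ref{sec:prelims} collects definitions and the results that we cite. Section~\ref{sec:algorithm} sparsifies the instance, shrinks its pieces, solves the resulting small instance, and then combines these steps. Section~\ref{sec:conclusion} discusses what remains open.

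\section{Preliminaries}
\label{sec:prelims}

\subsection{Notation}

Graphs are finite, simple, and undirected. For a vertex set $C$, the set $N(C)$ consists of the vertices outside $C$ that have a neighbor in $C$. We call $C$ connected if it induces a connected graph. Logarithms are binary. Throughout, $\Pi$ is a fixed admissible class and $\eta\geq1$ bounds the treewidth of its members. Hidden constants may depend on $\Pi$ and $\eta$.

\subsection{Treewidth and Treedepth}

Tree decompositions $(T,\beta)$ are rooted and have at most two children per node. For a node $x$, let $V_x$ be the union of the bags in the subtree of $x$. We use the following standard facts about an $n$-vertex graph $H$ with $\tw(H)\leq\eta$; see~\cite{Book} for background.
\begin{itemize}
 \item Every minor of $H$ has treewidth at most $\eta$.
 \item $H$ is $\eta$-degenerate. So it has at most $\eta n$ edges and at most $2^\eta n+1$ cliques, each of size at most $\eta+1$.
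 \item For all nonnegative vertex weights, one can delete at most $\eta+1$ vertices so that every remaining component has at most half of the total weight.
\end{itemize}
One can test $\tw(H)\leq\eta$ and find a corresponding decomposition in linear time~\cite{Bodlaender}.

An \emph{elimination forest} of $H$ is a rooted forest on $V(H)$ in which one end of each edge of $H$ is an ancestor of the other. The \emph{treedepth} of $H$ is the least depth of such a forest. As in~\cite{HK}, $\tree[v]$ consists of $v$ and its descendants.

The next two lemmas are known from kernelization~\cite{FLMS,Gajarsky,Kim}. We include their short proofs.

\begin{lem}
\label{lem:traces}
Let $\tw(H)\leq\eta$, let $K\subseteq V(H)$, and let $C_1,\dots,C_m$ be disjoint connected subsets of $V(H)\setminus K$. Then there are $\Oh(|K|+1)$ distinct sets $N(C_i)\cap K$, and at most $\eta|K|$ indices $i$ satisfy $|N(C_i)\cap K|\geq\eta+2$.
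\end{lem}

\begin{proof}
Start with the edgeless graph $Q$ on $K$. For $i=1,\dots,m$, if $N(C_i)\cap K$ contains two vertices that are not yet adjacent in $Q$, join one such pair and call $i$ \emph{used}. The final graph $Q$ is a minor of $H$, so at most $\eta|K|$ indices are used. For every other index, $N(C_i)\cap K$ is a clique of $Q$. The bounds on the number and size of cliques finish the proof.
\end{proof}

\begin{lem}
\label{lem:closure}
Let $(T,\beta)$ be a tree decomposition of $H$ of width at most $\eta$, and let $Z\subseteq V(T)$. In polynomial time we can find a set $W\supseteq\bigcup_{z\in Z}\beta(z)$ of size $\Oh(|Z|)$ and a partition of $V(H)\setminus W$ into $\Oh(|Z|+1)$ sets $P$, each with $N(P)\subseteq W$ and $|N(P)|\leq2\eta+2$.
\end{lem}

\begin{proof}
Let $Z'$ be the closure of $Z$ under lowest common ancestors, and let $W$ be the union of its bags. Then $|Z'|\leq2|Z|$, and $T-Z'$ has at most $2|Z'|+1$ components, each adjacent to at most two nodes of $Z'$. For each component, let $P$ consist of the vertices outside $W$ that occur in its bags. A vertex outside $W$ occurs in only one component, so these sets are disjoint and pairwise nonadjacent. A neighbor of $P$ occurs both in the component and in a bag of $Z'$. Hence it lies in one of the at most two adjacent bags.
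\end{proof}

\subsection{Types}

A \emph{boundaried graph} is a graph $J$ with a linearly ordered independent set $B$, its \emph{boundary}. The other vertices are \emph{inner} vertices. For disjoint sets $P,B\subseteq V(G)$, let $G\langle P,B\rangle$ be the boundaried graph with inner vertices $P$, boundary $B$, and those edges of $G[P\cup B]$ that have an end in $P$. Boundaries are ordered by a fixed order on $V(G)$.

For a graph $Q$ with $B\subseteq V(Q)$, we obtain $Q\oplus J$ from the disjoint union of $Q$ and $J$ by identifying the two copies of $B$. Two boundaried graphs with boundary $B$ are \emph{equivalent}, written $J\equiv J'$, if
\[
 Q\oplus J\in\Pi\iff Q\oplus J'\in\Pi\qquad\text{for all such }Q.
\]
We call $J$ \emph{alive} if $Q\oplus J\in\Pi$ for some $Q$; this implies $\tw(J)\leq\eta$. The \emph{type} of $J$ is its equivalence class after the boundary is renamed to $1,\dots,|B|$ in order.

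The definition gives the following \emph{replacement property}. Let $P$ be a set of inner vertices of $J$, and let $N(P)\subseteq B'\subseteq V(J)\setminus P$. Replacing $J\langle P,B'\rangle$ by an equivalent boundaried graph does not change the type of $J$, because the rest of $J$ can be regarded as part of $Q$.

CMSO is the logic that quantifies over vertices, edges, and sets of them, and can test set sizes modulo constants. We need only the following fact about it.

\begin{thm}[Courcelle~\cite{Courcelle}; see also~\cite{Meta}]
\label{thm:courcelle}
Membership in an admissible class can be tested in polynomial time, and for every boundary size there are finitely many types.
\end{thm}

For boundaries of bounded size we fix one \emph{representative} of each type. Finitely many graphs $Q$ suffice to distinguish these types, so the type of a given boundaried graph with such a boundary can be computed in polynomial time.

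\subsection{Contraction Theorem}

ETH was refuted by a fast algorithm for contracting Boolean tensor networks. We use it in the following form.

\begin{thm}[{\cite[Theorem~D.1]{OpenAI}}, in the formulation of~\cite{KKN}]
\label{thm:contraction}
Consider $N\geq2$ Boolean variables and a collection of constraints. Suppose that each constraint reads at most $N^{9/10}$ variables and is given by a circuit of size $N^{\Oh(1)}$, and that the numbers of variables read sum to $\Oh(N)$. Then one can decide deterministically, in time $2^{\Oh(N/\sqrt{\log N})}$ and space $N^{\Oh(1)}$, whether some assignment satisfies all constraints.
\end{thm}

By fixing the variables one at a time, we can also find a satisfying assignment within these bounds.

\section{Deletion to Admissible Classes}
\label{sec:algorithm}

\subsection{Setup}

\begin{center}
\begin{tabular}{lp{0.72\textwidth}}
\hline\hline
\multicolumn{2}{l}{\textsc{$\Pi$-Deletion}}\\[2pt]
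\textbf{Input:} & A graph $G=(V,E)$ on $n$ vertices and an integer $k\leq n$.\\
\textbf{Question:} & Is there a set $X\subseteq V$ with $|X|\leq k$ and $G-X\in\Pi$?\\
\hline\hline
\end{tabular}
\end{center}

We assume $k\geq4$, as smaller values can be handled by brute force. Until the proof of Theorem~\ref{thm:main}, we also assume that we are given a set $S$ with $|S|\leq k+1$ and $\tw(G-S)\leq\eta$. An integer $R\geq2$, later set to a small power of $\log k$, trades the number of branches against the size of the instances they produce. In the next definition, $c_0$ is a sufficiently large constant that depends only on $\eta$.

\begin{dfn}
An \emph{$R$-decomposition} of a graph $G'$ is a partition of $V(G')$ into a \emph{core} $Y$ and \emph{pieces} $P_1,\dots,P_m$ such that $N(P_i)\subseteq Y$ and $\tw(G'[P_i])\leq\eta$ for all $i$, and
\[
 |Y|\leq c_0k,\qquad |E(G'[Y])|\leq c_0kR^4,\qquad m\leq c_0kR^2,\qquad |N(P_i)|\leq c_0R^4.
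\]
\end{dfn}

\subsection{Sparsification}

\begin{lem}
\label{lem:sparsify}
Given $G$, $k$, $S$, and $R$, we can list, in time $\Oh^*(2^{\Oh(k\log R/R)})$ and polynomial space, $2^{\Oh(k\log R/R)}$ sets $D\subseteq V$, each with an $R$-decomposition of $G-D$, such that the following holds. Every $X\subseteq V$ with $|X|\leq k$ and $\tw(G-X)\leq\eta$ contains one of the listed sets.
\end{lem}

\begin{proof}
Fix such a set $X$. We describe a deterministic polynomial-time procedure that asks yes-or-no questions about $X$. It outputs a set $D\subseteq X$ and an $R$-decomposition of $G-D$. It asks at most $q=\Oh(k)$ questions, and at most $y=\Oh(k/R)$ answers are yes.

This suffices. We run the procedure on every answer sequence of length $q$ with at most $y$ yes-answers, and discard runs that ask too many questions or do not produce an $R$-decomposition. The number of sequences is
\[
 \sum_{j\leq y}\binom qj\leq R^y\Bigl(1+\frac1R\Bigr)^q=2^{\Oh(k\log R/R)}.
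\]

The procedure maintains sets $I\subseteq V\setminus X$ and $D\subseteq X$, both initially empty. Vertices outside $I\cup D$ are \emph{undecided}. To \emph{query} an undecided vertex $v$ means to ask whether $v\notin X$, and then to add $v$ to $I$ or to $D$ accordingly. Only vertices of a set of size $\Oh(k)$ will ever be queried.

\medskip\noindent\textbf{Phase 1: Small neighborhoods.}
Compute a tree decomposition $(T,\beta)$ of $G-S$ of width at most $\eta$. We will mark some of its nodes, and $W$ denotes the union of the currently marked bags. Call a connected set $C\subseteq V\setminus(S\cup W)$ \emph{large} if it has at least $R+\eta+1$ neighbors in $S\setminus D$. Process the nodes $x$ of $T$ in postorder. While $G[V_x\setminus W]$ has a large component $C$, ask:
\begin{quote}
 Does $C$ have at most $\eta+1$ neighbors in $S\setminus X$?
\end{quote}
If so, query all undecided vertices of $N(C)\cap S$. If not, mark $x$ and call $C$ its \emph{witness}.

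Since $W$ and $D$ only grow, we have the following invariant: once $x$ has been processed, $V_x\setminus W$ contains no large set. Marking $x$ ends the loop at $x$, because each connected subset of $V_x\setminus\beta(x)$ lies in $V_{x'}$ for a child $x'$ of $x$.

A yes-answer to the displayed question leads to at least $R$ new vertices in $D$, and to at most $\eta+1$ further yes-answers. As $|D|\leq k$, this phase has $\Oh(k/R)$ yes-answers.

The witnesses are pairwise disjoint. Indeed, let $C'$ be a witness found after $x$ was marked. It is connected and avoids $\beta(x)$. If it met $V_x$, it would lie in $V_x\setminus W$, contrary to the invariant. At most $k$ witnesses meet $X$. Every other witness is connected in $G-X$ and has at least $\eta+2$ neighbors in $S\setminus X$. By Lemma~\ref{lem:traces}, there are at most $\eta(k+1)$ of those. Hence $\Oh(k)$ nodes are marked and $\Oh(k)$ questions are asked.

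Now enlarge $W$ by applying Lemma~\ref{lem:closure} to $G-S$ and the marked nodes. Set $Y_1=(S\cup W)\setminus D$, so that $|Y_1|=\Oh(k)$. The sets $W$ and $Y_1$ stay fixed from now on. Let $\mathcal N$ be the set family consisting of
\begin{itemize}
 \item the sets $N(C)\cap Y_1$, for the components $C$ of $G-S-W$, and
 \item the edges of $G[Y_1]$.
\end{itemize}
By the invariant at the root and Lemma~\ref{lem:closure}, every member of $\mathcal N$ has size at most $R+3\eta+2$.

Let $K=Y_1\setminus X$. The family $\mathcal N$ may be large, but it has few intersections with $K$:
\begin{equation}
\label{eq:traces}
 |\{B\cap K\mid B\in\mathcal N\}|=\Oh(k).
\end{equation}
To see this, note that at most $k$ components meet $X$, and Lemma~\ref{lem:traces} applies in $G-X$ to all others. The edges contribute the at most $\eta|K|$ edges of $G[K]$, together with sets of size at most one.

\medskip\noindent\textbf{Phase 2: Small degrees among undecided vertices.}
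Let $\Gamma$ be the graph on $Y_1$ in which two vertices are adjacent if some member of $\mathcal N$ contains both. By~\eqref{eq:traces}, $\Gamma[K]$ has $\Oh(kR^2)$ edges. While some undecided $v\in Y_1$ has at least $R^4$ undecided neighbors in $\Gamma$, query $v$. If $v\notin X$, also ask:
\begin{quote}
 Does $v$ have degree at most $R^3$ in $\Gamma[K]$?
\end{quote}
If so, query all undecided neighbors of $v$ in $\Gamma$.

Each iteration decides $v$, so there are $\Oh(k)$ questions. An iteration with $v\in X$ has no yes-answer. Only $\Oh(k/R)$ vertices have degree more than $R^3$ in $\Gamma[K]$, and an iteration for such a vertex has one yes-answer. Every other iteration decides at least $R^4$ vertices and has at most $R^3+2$ yes-answers. In total, this phase has $\Oh(k/R)$ yes-answers.

Let $I_2$ be the set $I$ at the end of this phase, and let $U$ be the set of vertices of $Y_1$ that are undecided at that moment. The maximum degree of $\Gamma[U]$ is less than $R^4$.

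\medskip\noindent\textbf{Phase 3: Few connections between $I_2$ and $U$.}
Let $\mathcal A=\{B\cap I_2\mid B\in\mathcal N\}$, and for $A\in\mathcal A$ let
\[
 \Lambda(A)=\bigcup\{B\cap U\mid B\in\mathcal N,\ B\cap I_2=A\}.
\]
Since $I_2\subseteq K$, the set $B\cap K$ determines $B\cap I_2$. Thus a pair $(A,u)$ with $u\in\Lambda(A)\cap K$ is determined by a set $B\cap K$ and one of its $\Oh(R)$ elements. By~\eqref{eq:traces},
\begin{equation}
\label{eq:links}
 |\mathcal A|=\Oh(k)\qquad\text{and}\qquad\sum_{A\in\mathcal A}|\Lambda(A)\cap K|=\Oh(kR).
\end{equation}
Process each $A\in\mathcal A$ once. Let $U_A$ be the set of currently undecided vertices of $\Lambda(A)$. If $|U_A|\geq R$, ask:
\begin{quote}
 Is $|U_A\cap K|\leq|U_A|/R$?
\end{quote}
If so, query all of $U_A$.

Again there are $\Oh(k)$ questions. The queried sets $U_A$ are disjoint, and each accounts for at most $1+|U_A|/R\leq2|U_A|/R$ yes-answers. So this phase also has $\Oh(k/R)$ yes-answers.

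From now on, $D$ denotes the final set. If $U_A$ was queried, then $\Lambda(A)\setminus D\subseteq K$. Otherwise $\Lambda(A)\setminus D\subseteq K\cup U_A$ and $|U_A|\leq R+R|\Lambda(A)\cap K|$. With~\eqref{eq:links}, we obtain
\begin{equation}
\label{eq:labels}
 \sum_{A\in\mathcal A}|\Lambda(A)\setminus D|=\Oh(kR^2).
\end{equation}

\medskip\noindent\textbf{The decomposition.}
The core is $Y=Y_1\setminus D$. Give each $B\in\mathcal N$ the \emph{label} $(B\cap I_2,u)$, where $u$ is the first vertex of $(B\cap U)\setminus D$, or $u=\bot$ if that set is empty. By~\eqref{eq:links} and~\eqref{eq:labels}, there are $\Oh(kR^2)$ labels. Each component $C$ of $G-S-W$ receives the label of $N(C)\cap Y_1$, and the components with a common label form one piece.

Every piece avoids $S$ and therefore has treewidth at most $\eta$. If its label is $(A,u)$, then each of its neighbors in $G-D$ lies in $A$, equals $u$, or is adjacent to $u$ in $\Gamma[U]$. So it has $\Oh(R^4)$ neighbors. Finally, an edge of $G[Y]$ with an end in $I_2$ is determined by its label, and there are at most $|U|R^4$ other edges in $G[Y]$. Hence we have an $R$-decomposition of $G-D$.
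\end{proof}

\subsection{Shrinking the Pieces}

The boundaries of our pieces grow with $R$, so we cannot treat their number of types as a constant. It is enough to replace each piece by some equivalent graph whose size is linear in the size of the boundary.

\begin{lem}
\label{lem:shrink}
Given a boundaried graph $J$ with boundary $B$ and $\tw(J)\leq\eta$, we can compute in polynomial time an equivalent boundaried graph with $\Oh(|B|+1)$ vertices.
\end{lem}

\begin{proof}
In a tree decomposition of $J$, choose for each vertex of $B$ one node whose bag contains it, and apply Lemma~\ref{lem:closure}. For each of the $\Oh(|B|+1)$ resulting sets $P$, replace $J\langle P,N(P)\rangle$ by the representative of its type. These representatives have bounded size because $|N(P)|\leq2\eta+2$. The result is equivalent to $J$ by the replacement property.
\end{proof}

\begin{dfn}
Let $P,B\subseteq V$ be disjoint. A \emph{list for $(P,B)$} is a set of pairs $(X,J)$ with $X\subseteq P$ and $J\equiv G\langle P\setminus X,B\rangle$ that has the following property. Whenever $X^*\subseteq P$ and $G\langle P\setminus X^*,B\rangle$ is alive, some pair $(X,J)$ in the list satisfies $|X|\leq|X^*|$ and $J\equiv G\langle P\setminus X^*,B\rangle$.
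\end{dfn}

\begin{lem}
\label{lem:lists}
If $\tw(G[P])\leq\eta$ and $|B|\leq t$, where $t\geq1$, then we can compute a list for $(P,B)$ in time $\Oh^*(2^{\Oh(t^2)})$. Its graphs are pairwise distinct, and their inner vertices are taken from a fixed set of $\Oh(t)$ names.
\end{lem}

\begin{proof}
Take a nice tree decomposition of $G[P]$ with empty root and leaf bags~\cite{Book}, and let $P_x=V_x\setminus\beta(x)$. Working bottom-up, we compute a list for $(P_x,B\cup A)$ for every node $x$ and every $A\subseteq\beta(x)$.
\begin{itemize}
 \item At a leaf, the only pair consists of $X=\emptyset$ and the edgeless graph on $B$.
 \item Suppose that $x$ introduces $v$. Then $v$ has no neighbor in $P_x$. Take the child's list for $A\setminus\{v\}$, and add $v$ as an isolated boundary vertex if $v\in A$.
 \item Suppose that $x$ forgets $v$. Take the child's pairs for $A$ and add $v$ to $X$. Also take the child's pairs for $A\cup\{v\}$, join $v$ to its $G$-neighbors in $B\cup A$, and make $v$ an inner vertex.
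 \item At a join node, combine every pair of one child with every pair of the other. Unite the deletion sets and glue the graphs along $B\cup A$.
\end{itemize}
These operations generate all graphs $G\langle P_x\setminus X^*,B\cup A\rangle$ from the corresponding graphs at the children. They respect equivalence, and if the result is alive then so are the operands. Hence they turn lists into lists.

After each step, discard the graphs of treewidth more than $\eta$, since they are not alive. Shrink the others by Lemma~\ref{lem:shrink} and rename their inner vertices. For each resulting graph keep one pair with smallest $|X|$. We still have a list, and it has $2^{\Oh(t^2)}$ entries because its graphs use $\Oh(t)$ vertex names. At the root we obtain a list for $(P,B)$.
\end{proof}

\subsection{Constraint Systems with Light Solutions}

Our certificates will use polynomially many variables, far too many for Theorem~\ref{thm:contraction}. However, few of them will be true, and most true variables will have short descriptions. We show that this is enough.

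\begin{dfn}
Fix a constant $C$. An \emph{$L$-system} consists of at most $L^C$ Boolean variables and at most $L^C$ constraints with the following properties.
\begin{enumerate}
 \item Every variable occurs in at most $C$ constraints.
 \item Every variable has a positive integer \emph{length} of at most $C\log L$. For each $\lambda$, at most $L4^\lambda$ variables have length $\lambda$.
 \item Every constraint maps the values of its variables to a cost in $\{0,\dots,L\}\cup\{\infty\}$, and is given by a circuit of size $L^{\Oh(1)}$.
\end{enumerate}
The cost of an assignment is the sum of the costs of all constraints. An assignment is \emph{light} if the lengths of its true variables sum to at most $L$ and every constraint contains at most $\sqrt L$ true variables.
\end{dfn}

\begin{lem}
\label{lem:light}
Given an $L$-system and $b\leq L$, we can find an assignment of cost at most $b$, or conclude that no light assignment has cost at most $b$, in time $2^{\Oh(L/\sqrt{\log L})}$ and space $L^{\Oh(1)}$.
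\end{lem}

\begin{proof}
We may assume that $L$ exceeds any fixed constant and that every variable occurs in some constraint. Suppose that there is a light assignment of cost at most $b$. It has at most $L$ true variables, and these have at most $CL$ occurrences.

Order the variables and the constraints arbitrarily. Greedily cut the variables into $\Oh(L^{1/5})$ intervals $\mathcal V_i$, each with at most $2L^{4/5}$ true variables. Likewise, cut the constraints into $\Oh(L^{1/5})$ intervals $\mathcal C_j$, each with at most $2L^{4/5}$ occurrences of true variables. This is possible because one constraint has at most $\sqrt L$ such occurrences. Let $b_j$ be the total cost of $\mathcal C_j$. Let $\mathcal V_{ij\lambda}$ be the set of variables in $\mathcal V_i$ that have length $\lambda$ and occur in $\mathcal C_j$. Denote its size by $n_{ij\lambda}$ and its number of true variables by $a_{ij\lambda}$.

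We enumerate all choices of the intervals, the numbers $a_{ij\lambda}$, and the numbers $b_j$ with $\sum_jb_j\leq b$. There are $2^{\Oh(L^{2/5}\log^2L)}$ choices. For each choice we build an instance for Theorem~\ref{thm:contraction}.

For every triple $(i,j,\lambda)$, introduce $\lceil\log\binom{n_{ij\lambda}}{a_{ij\lambda}}\rceil$ new bits. They hold the lexicographic index of a subset of $\mathcal V_{ij\lambda}$ of size $a_{ij\lambda}$, which can be decoded in polynomial time. There are two kinds of new constraints, and both reject invalid indices.
\begin{itemize}
 \item The constraint for $\mathcal V_i$ decodes all subsets with first index $i$. It checks, for every variable of $\mathcal V_i$, that this variable is selected from all of the sets $\mathcal V_{ij\lambda}$ that contain it, or from none.
 \item The constraint for $\mathcal C_j$ decodes all subsets with second index $j$ and sets exactly the selected variables to true. It checks that $\mathcal C_j$ then has total cost at most $b_j$.
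\end{itemize}
Every solution of the new instance decodes to an assignment of cost at most $b$. For the correct choice, the light assignment gives a solution.

It remains to bound the size of the instance for the correct choice. A triple uses $\Oh(a_{ij\lambda}\log L)$ bits, so every new constraint reads $\Oh(L^{4/5}\log L)$ bits. The inequality $\binom na z^a\leq e^{nz}$ with $z=8^{-\lambda}$ gives
\[
 \sum_{i,j,\lambda}\log\binom{n_{ij\lambda}}{a_{ij\lambda}}
 \leq\sum_{i,j,\lambda}\bigl(3\lambda a_{ij\lambda}+2\cdot8^{-\lambda}n_{ij\lambda}\bigr)
 \leq3CL+2CL\sum_{\lambda\geq1}2^{-\lambda}=5CL.
\]
Here we used that each variable lies in at most $C$ of the sets $\mathcal V_{ij\lambda}$. Rounding up adds $\Oh(L^{2/5}\log L)$ bits, and each bit is read by two constraints. After padding to $N=\lceil6CL\rceil$ bits, Theorem~\ref{thm:contraction} applies. We skip all choices that violate these size bounds.
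\end{proof}

\subsection{Elimination Forests as Certificates}

We first construct the elimination forests that our certificates describe. Property~3 below is what makes the descriptions short.

\begin{lem}
\label{lem:forest}
Let $\tw(H)\leq\eta$, and let $\wt$ assign positive integer weights of total at most $M\geq16$ to the vertices of $H$. Then $H$ has an elimination forest such that
\begin{enumerate}
 \item every set $\tree[v]$ is connected and has at most $6(\eta+1)$ neighbors,
 \item the depth is $\Oh(\log M)$, and
 \item $\sum_{v\in V(H)}\min\{\wt(\tree[v]),\log M\}=\Oh(M\log\log M)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $a=\eta+1$. We build the forest in rounds. A round handles a connected set $C$ with $|N(C)|\leq4a$, and the first rounds handle the components of $H$.

Choose $Z_1\subseteq C$ of size at most $a$ such that every component of $H[C]-Z_1$ has weight at most $\wt(C)/2$. Choose $Z_2\subseteq V(H)$ of size at most $a$ such that every component of $H-Z_2$ contains at most $2a$ vertices of $N(C)$. Let $Z=Z_1\cup(Z_2\cap C)$, which is nonempty.

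Starting with $C'=C$, proceed as follows. If $C'$ meets $Z$, make a vertex $v\in C'\cap Z$ the root of the subtree on $C'$, and continue below $v$ with each component of $H[C']-v$. In this case $\tree[v]=C'$ is connected, and its neighbors lie in $N(C)\cup Z$. This proves property~1. If $C'$ avoids $Z$, then it is a component of $H[C]-Z$, and we start a new round for it. This is allowed: a neighbor of $C'$ outside $Z_1\cup Z_2$ is a vertex of $N(C)$ in the component of $H-Z_2$ that contains $C'$, so $|N(C')|\leq4a$.

Each round places at most $2a$ vertices, and the weight at least halves from one round to the next. This proves property~2. It also shows that the rounds with $2^i\leq\wt(C)<2^{i+1}$ handle disjoint sets, so there are at most $M/2^i$ of them. The sum in property~3 is therefore at most
\[
 \sum_{i\geq0}2a\cdot\frac M{2^i}\cdot\min\{2^{i+1},\log M\}=\Oh(M\log\log M).\qedhere
\]
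\end{proof}

We describe a subgraph of a graph $\host$ by \emph{presence bits} $x_v$ and $x_e$, one for each vertex and each edge of $\host$.

\begin{lem}
\label{lem:select}
Let $\host$ be a graph with $|V(\host)|+2|E(\host)|\leq M$. Suppose that we are given tables of cost functions with values in $\{0,\dots,M\}\cup\{\infty\}$. Each function reads $\Oh(\log M)$ presence bits, and the number of functions and the total number of bits read are $\Oh(M)$. For $b\leq M$, we can find a subgraph $H\in\Pi$ of $\host$ with total cost at most $b$, or conclude that there is none, in time $2^{\Oh(M\log\log M/\sqrt{\log M})}$ and space $M^{\Oh(1)}$.
\end{lem}

\begin{proof}
We test the empty subgraph directly, and we may assume that $M$ is large. Fix an order on $V(\host)$ and an adjacency list for each vertex. Let $w=6(\eta+1)$. We build an $L$-system with $L=\Theta(M\log\log M)$.

\medskip\noindent\textbf{Tokens and records.}
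A \emph{token} is a tuple $(B,h,i,\tau)$, where $B\subseteq V(\host)$ has size at most $w$, $0\leq h<M$, $1\leq i\leq M$, and $\tau$ is a type with boundary size $|B|$. It is meant to summarize several sibling subtrees at level $h$ that all have neighborhood $B$. The last of them has position $i$, and together they have type $\tau$.

A \emph{record at a vertex $v$} consists of the following data.
\begin{itemize}
 \item One \emph{produced} token $(B,h,i,\tau)$ with $v\notin B$.
 \item A set of \emph{listed} edges of $\host$ between $v$ and $B$.
 \item For each $A\subseteq B$, at most one \emph{consumed} token $(A\cup\{v\},h+1,i_A,\tau_A)$.
 \item At most one further consumed token $(B,h,i',\tau')$ with $i'<i$, called the \emph{predecessor}.
\end{itemize}
We require that $\tau$ is the type of the following graph with boundary $B$. Start with the vertices $B\cup\{v\}$ and the listed edges. For each consumed token, glue on a fresh copy of the representative of its type along the vertex set that the token names.

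\medskip\noindent\textbf{Codes.}
Let $\wt(v)=1+\deg_{\host}(v)$, so the total weight is at most $M$. The \emph{distance} from $v$ to $u$ is the least weight of a path from $v$ to $u$ in $\host$, not counting $u$, or $\infty$ if there is no such path. Sort all vertices by their distance from $v$, breaking ties by the fixed order, and let $\rank_v(u)$ be the index of $u$ in this list.

A path from $v$ can be written as a binary string, in which a step to the $j$-th neighbor is written $0^{j-1}1$. A vertex at distance at most $s$ is reached by a string of length at most $s$. Hence
\begin{equation}
\label{eq:rank}
 \rank_v(u)\leq\min\{2^{s+1},M\}\qquad\text{if $u$ has distance at most $s$ from $v$.}
\end{equation}

A \emph{code} for a record at $v$ consists of $v$ and the following sequence of $\Oh(1)$ positive integers.
\begin{enumerate}
 \item A header of bounded size. It gives $|B|$, all types, which edges are listed, which optional tokens are present, and, if $B\neq\emptyset$, a distinguished element $p\in B$. It refers to elements of $B$ by their order in $B$.
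 \item The numbers $\rank_v(u)$ for $u\in B$, and the number $h+1$.
 \item The number $\rank_v(z)$ for a vertex $z$ that determines $i$. If $B\neq\emptyset$, then $z$ is the $i$-th neighbor of $p$. If $B=\emptyset$, then $z$ is the $i$-th vertex of $\host$.
 \item The numbers $i_A$ and the difference $i-i'$, as far as these tokens are present.
\end{enumerate}
A code determines its record. Its \emph{length} is the total number of binary digits in the sequence, which is $\Oh(\log M)$. There are $M^{\Oh(1)}$ codes. At most $M4^\lambda$ of them have length $\lambda$, since a sequence is determined by its $\lambda$ digits and the places where its numbers end.

\medskip\noindent\textbf{The system.}
The variables are the presence bits, one variable for each code, and one \emph{final} variable for each token $(\emptyset,0,i,\tau)$ such that the graphs of type $\tau$ belong to $\Pi$. A final variable consumes its token. A code variable has the length of its code, and all other variables have length $1$. The constraints are the given cost functions and the following requirements, each of which costs $0$ if it holds and $\infty$ otherwise.
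\begin{enumerate}
 \item[(a)] For each vertex $v$, the number of true codes at $v$ equals $x_v$.
 \item[(b)] For each edge $e$, the number of true codes that list $e$ equals $x_e$.
 \item[(c)] For each token, the numbers of true variables that produce it and that consume it are both $0$ or both $1$.
 \item[(d)] Exactly one final variable is true.
\end{enumerate}
Code variables and final variables occur in $\Oh(1)$ constraints. To get the same for presence bits, use a separate copy for each occurrence and link the copies by a chain of equality constraints. This adds $\Oh(M)$ variables. We obtain an $L$-system for $L=\lceil cM\log\log M\rceil$, where $c$ is a sufficiently large constant.

\medskip\noindent\textbf{Soundness.}
Consider an assignment of finite cost. Let the parent of a true code be the true variable that consumes its produced token. When we pass from a code to a parent that is also a code, the pair $(-h,i)$ of the produced token increases lexicographically. So there are no cycles, and by (c) and (d) the true codes form a single tree below the true final variable.

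For a true code $r$, let $v_r$ be its vertex, and let $B_r$ and $\tau_r$ come from its produced token. Let $V_r$ be the set of vertices of the codes in its subtree. By (a), distinct true codes have distinct vertices. If $r'$ is a child of $r$, then $B_{r'}\subseteq B_r\cup\{v_r\}$, and the topmost code has an empty boundary. It follows that every element of $B_r$ is the vertex of a proper ancestor of $r$. Therefore the sets $V_{r'}$, for the children $r'$ of $r$, are disjoint from each other and from $B_r\cup\{v_r\}$.

Let $J_r$ have inner vertices $V_r$, boundary $B_r$, and the edges listed in the subtree of $r$. We claim that $J_r$ is a boundaried graph of type $\tau_r$. Assume this for the children $r'$ of $r$. By the disjointness just shown, $J_r$ arises from $B_r\cup\{v_r\}$ and the edges listed by $r$ by gluing on the graphs $J_{r'}$. The replacement property and the definition of a record now give the claim.

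For the topmost code $r$, we conclude that $J_r\in\Pi$. By (a) and (b), the presence bits describe exactly $J_r$. So they describe a subgraph in $\Pi$ whose cost is the cost of the assignment.

\medskip\noindent\textbf{Completeness.}
Let $H\in\Pi$ be a nonempty subgraph of $\host$, and take an elimination forest of $H$ from Lemma~\ref{lem:forest}. For $v\in V(H)$, let $B_v=N_H(\tree[v])$, and let $h_v$ be the number of proper ancestors of $v$.

Suppose that $v$ has a parent $p$. Then $B_v\subseteq B_p\cup\{p\}$, and $p\in B_v$ because $\tree[p]$ is connected. Choose a neighbor $z_v\in\tree[v]$ of $p$, and let $i_v$ be its index in the adjacency list of $p$. If $v$ is a root, let $z_v=v$, and let $i_v$ be its index in $V(\host)$. We regard the roots as siblings. Siblings then have distinct positions $i_v$.

Group siblings into \emph{classes} according to $B_v$, and sort each class by position. Let $\tau_v$ be the type of $H\langle P_v,B_v\rangle$, where $P_v$ is the union of the sets $\tree[u]$ over all $u$ in the class of $v$ with $i_u\leq i_v$. The record at $v$ produces $(B_v,h_v,i_v,\tau_v)$ and lists the edges of $H$ from $v$ to its ancestors. It consumes the token of the previous vertex in its class, if there is one, and the token of the last vertex in each class of its children. By the replacement property, this is a record. We encode it with $z=z_v$ and with the parent of $v$ as $p$.

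The produced tokens are distinct, because $B_v$ determines the parent as its deepest vertex, and $i_v$ then determines $v$. Set to true these codes, the presence bits of $H$, and the final variable for the token of the last root. Then (a)--(d) hold, and the assignment has the same cost as $H$.

We check that it is light. Every constraint contains $\Oh(\log M)$ true variables. The lengths add up as follows.
\begin{itemize}
 \item Headers, presence bits, and the final variable contribute $\Oh(M)$.
 \item Since $\tree[v]$ is connected, $z_v$ and the vertices of $B_v$ have distance at most $\wt(\tree[v])$ from $v$. By~\eqref{eq:rank} and property~3 of Lemma~\ref{lem:forest}, the ranks contribute $\Oh(M\log\log M)$.
 \item The numbers $h_v+1$ are $\Oh(\log M)$, so they contribute $\Oh(M\log\log M)$.
 \item A record at $v$ has at most $2^w$ numbers $i_A$, each at most $\deg_{\host}(v)$. They contribute $\Oh(M)$.
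 \item The differences $i-i'$ in one class of children of $p$ sum to at most $\deg_{\host}(p)$, and $p$ has at most $2^w$ such classes. The differences among the roots sum to at most $M$. Together they contribute $\Oh(M)$.
\end{itemize}
The total is at most $L$ when $c$ is large enough. Lemma~\ref{lem:light} now gives the required algorithm.
\end{proof}

\subsection{The Algorithm}

\begin{lem}
\label{lem:compress}
Given $G$, $k$, and a set $S$ with $|S|\leq k+1$ and $\tw(G-S)\leq\eta$, we can find a set $X$ with $|X|\leq k$ and $G-X\in\Pi$, or conclude that there is none, in time $\Oh^*(2^{\Oh(k/(\log k)^{1/23})})$ and polynomial space.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:sparsify} with $R=\lceil(\log k)^{1/22}\rceil\geq2$. Consider a listed set $D$ with $|D|\leq k$. Let $Y,P_1,\dots,P_m$ be its decomposition, and let $\partial_i$ be the neighborhood of $P_i$ in $G-D$. For every $i$ and every $B\subseteq\partial_i$, compute a list for $(P_i,B)$ by Lemma~\ref{lem:lists}. We take the inner vertices of all lists for $P_i$ from a set $Q_i$ of $\Oh(R^4)$ new vertices, where the sets $Q_i$ are disjoint.

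Let $\host$ have vertex set $Y\cup Q_1\cup\dots\cup Q_m$. Its edges are those of $G[Y]$ and, for each $i$, all pairs in $Q_i\cup\partial_i$ with an end in $Q_i$. We use three kinds of cost functions.
\begin{itemize}
 \item A vertex of $Y$ costs $1$ if it is absent and $0$ otherwise.
 \item An edge $e=\{u,v\}$ of $G[Y]$ costs $0$ if $x_e=x_ux_v$ and $\infty$ otherwise.
 \item The function for $P_i$ reads the bits of the vertices in $Q_i\cup\partial_i$ and of the edges with an end in $Q_i$. Let $B$ be the set of present vertices of $\partial_i$. If the bits describe the graph $J$ of a pair $(X_i,J)$ in the list for $(P_i,B)$, and $|X_i|\leq k$, then the cost is $|X_i|$. Otherwise it is $\infty$.
\end{itemize}
Each of the $\Oh(kR^2)$ piece functions reads $\Oh(R^8)=\Oh(\log k)$ bits. So Lemma~\ref{lem:select} applies with $M=\Theta(kR^{10})$, and we run it with budget $b=k-|D|$.

\medskip\noindent\textbf{Correctness.}
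Suppose that it finds a subgraph $H\in\Pi$. Let $X$ be the union of $D$, the set $Y\setminus V(H)$, and the sets $X_i$ of the selected pairs. Then $|X|\leq k$. Replacing each selected graph by the equivalent graph $G\langle P_i\setminus X_i,\partial_i\cap V(H)\rangle$ turns $H$ into $G-X$. Hence $G-X\in\Pi$.

Conversely, let $X$ be a solution. Since $\tw(G-X)\leq\eta$, some listed set $D$ is contained in $X$. For this $D$, each graph $G\langle P_i\setminus X,\partial_i\setminus X\rangle$ is alive. So the list for $(P_i,\partial_i\setminus X)$ contains an equivalent graph whose deletion set has size at most $|X\cap P_i|$. Making these replacements one at a time in $G-X$ gives a subgraph $H\in\Pi$ of $\host$ of cost at most $|X|-|D|\leq b$.

\medskip\noindent\textbf{Time and Space Analysis.}
Since $2^{\Oh(R^8)}=k^{o(1)}$, the lists and tables for one set $D$ take polynomial time. Apart from polynomial factors, the running time is $2^{\Oh(s)}$, where
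\[
 s=\frac{k\log R}R+\frac{kR^{10}\log\log k}{\sqrt{\log k}}
  =\Oh\Bigl(\frac{k\log\log k}{(\log k)^{1/22}}\Bigr)
  =\Oh\Bigl(\frac k{(\log k)^{1/23}}\Bigr).
\]
The sets $D$ are processed one at a time, so the space is polynomial.
\end{proof}

\begin{thm}
\label{thm:main}
For every CMSO-definable graph class $\Pi$ of bounded treewidth, there is a deterministic algorithm that solves \textsc{$\Pi$-Deletion} in time $2^{\Oh(k/(\log k)^{1/23})}n^{\Oh(1)}$ and polynomial space. It outputs a solution if one exists.
\end{thm}

\begin{proof}
It remains to find $S$, which we do by iterative compression~\cite{RSV}. The class $\Pi_\eta$ of all graphs of treewidth at most $\eta$ has finitely many forbidden minors~\cite{RS20}, so it is admissible. Let $V=\{v_1,\dots,v_n\}$ and $G_i=G[\{v_1,\dots,v_i\}]$.

Starting from $S_0=\emptyset$, we compute sets $S_i$ of size at most $k$ with $G_i-S_i\in\Pi_\eta$. To obtain $S_i$, apply Lemma~\ref{lem:compress} for the class $\Pi_\eta$ to $G_i$ and $S_{i-1}\cup\{v_i\}$. If a call fails, then no $k$ deletions reduce the treewidth of $G$ to at most $\eta$, and we reject. Otherwise we apply Lemma~\ref{lem:compress} for the class $\Pi$ to $G$ and $S_n$.
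\end{proof}

\subsection{Applications}

\begin{cor}
The following problems can be solved deterministically in time $\Oh^*(2^{\Oh(k/(\log k)^{1/23})})$ and polynomial space, where $k$ is the number of deleted vertices:
\begin{enumerate}
 \item \textsc{Feedback Vertex Set};
 \item \textsc{Planar $\mathcal F$-Deletion}, for every finite family $\mathcal F$ that contains a planar graph;
 \item deletion to treedepth, pathwidth, or treewidth at most $\eta$, for every fixed $\eta$;
 \item deletion to a tree, and deletion to a graph without even cycles.
\end{enumerate}
\end{cor}

\begin{proof}
Excluding a fixed minor is expressible in CMSO, and excluding a planar minor bounds the treewidth~\cite{RS5}. This gives item~2, and item~1 is the case $\mathcal F=\{K_3\}$. The classes in item~3 have bounded treewidth and are minor-closed, so they are admissible by~\cite{RS20}. The classes in item~4 are CMSO-definable. Trees have treewidth at most $1$. In a graph without even cycles every block is a vertex, an edge, or a cycle, so its treewidth is at most $2$.
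\end{proof}

In particular, the bound $\Oh^*(3^s)$ of~\cite{CNPPRW,HK} for \textsc{Feedback Vertex Set} with a given solution of size $s$ improves to $\Oh^*(2^{o(s)})$, still in polynomial space and now without randomness.

\begin{cor}
For every admissible class $\Pi$, a largest induced subgraph in $\Pi$ of an $n$-vertex graph can be found deterministically in time $2^{\Oh(n/(\log n)^{1/23})}$ and polynomial space.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} for $k=0,1,\dots,n$ and stop at the first solution.
\end{proof}

\section{Conclusion}
\label{sec:conclusion}

Deletion to any CMSO-definable class of bounded treewidth takes time subexponential in the solution size, and polynomial space suffices. The result is asymptotic, and we have not optimized the exponent $1/23$. It rests on Theorem~\ref{thm:contraction}, which comes from recent preprints. Some ingredient of that strength is unavoidable, since an $\Oh^*(2^{o(k)})$-time algorithm for \textsc{Feedback Vertex Set} itself refutes ETH.

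It matters that the constraint concerns the remaining graph. If we could also require the deleted set to be connected, then the class of edgeless graphs would give \textsc{Connected Vertex Cover}, and $\mathsf{FPT}=\mathsf{W[1]}$ would follow~\cite{KK}.

Two questions remain. First, our sparsification uses bounded treewidth throughout, so it says nothing about \textsc{Odd Cycle Transversal} or deletion to planar graphs. Do these problems have $\Oh^*(2^{o(k)})$-time algorithms? Second, we have not settled the question of Hegerfeld and Kratsch whether the bases $3$ and $4$ are optimal when the parameter is the treedepth alone. In that setting the solution may be much larger than the parameter, and the counting arguments of Lemma~\ref{lem:sparsify} no longer apply.

\end{document}
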